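# Selective Destruction: Wellordering the Supercompactness Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent that $\kappa$ is supercompact and, for every regular $\lambda$ at once, the Mitchell order wellorders the normal fine measures on $P_\kappa\lambda$. Consequently, $P_\gamma\gamma^+$ can carry exactly one normal fine measure.

Kunen [K70] found a model in which a measurable cardinal has only one normal measure. Mitchell [Mi74] found models in which the normal measures are linearly ordered by what is now called the Mitchell order, where $\mu\lhd\mu'$ means that $\mu$ belongs to the ultrapower by $\mu'$. By forcing over Kunen's model, Friedman and Magidor [FM09] obtained any number of normal measures up to $\kappa^{++}$. The recent work in [K25] and [AKP26] reaches larger cardinals by taking a uniqueness statement as a hypothesis.

For normal fine measures on $P_\kappa\lambda$ with $\lambda>\kappa$, there is no canonical model to start from, and much less is known. Apter, Cummings and Hamkins [ACH07] showed that for regular $\lambda$ there can be exactly $\lambda^+$ of them, leaving open whether there can be fewer. Goldberg [G18] proved from GCH and his Ultrapower Axiom that they are linearly ordered. That axiom, however, is not known to be consistent with $\kappa$ being even $\kappa^+$-supercompact, and linearity was expected to require a solution of the inner model problem [G20]. In this paper we obtain Goldberg's conclusion by forcing, for all regular $\lambda$ simultaneously. By a *$\lambda$-measure* we mean a $\gamma$-complete normal fine measure on $P_\gamma\lambda$ for some uncountable $\gamma\le\lambda$.

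**Main Theorem.** *Assume GCH, and suppose that $\kappa$ is supercompact with no inaccessible cardinal above it. Then there is a class forcing extension, preserving cofinalities and GCH, in which $\kappa$ is supercompact and the Mitchell order wellorders the $\lambda$-measures for every regular $\lambda$.*

The hypotheses can be arranged from any supercompact cardinal, by forcing GCH and then cutting off the universe. We also use global choice, which can be forced without adding sets.

One step of the proof borrows from the superdestruction argument of Hamkins and Shelah [HS98], in which one new subset of $\lambda$ destroys every normal fine measure on $P_\kappa\lambda$. Their analysis of the ultrapower tells us, already in the ground model, where every future $\lambda$-measure must concentrate. We can then add subsets of $\lambda$ which destroy measures selectively. The analysis rests on the following fact from [H98] and [HS98]. A subset of an ordinal is *fresh* over a model if the model contains all of its proper initial segments but not the set itself.

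**Key Lemma.** *Adding a Cohen real and then forcing with a countably closed poset adds no subset of an ordinal of uncountable cofinality that is fresh over the ground model.*

Freshness also explains which measures we keep. Under GCH, a $\lambda$-measure can be viewed as a subset of $\lambda^+$, and it is then fresh over its own ultrapower. We destroy it unless that ultrapower records its initial segments along a club in its version of $\lambda^{++}$. Any taller ultrapower will be able to put the segments together.

We first define the forcing, and then prove two theorems: the surviving measures are wellordered, and enough measures survive. Several tools are borrowed. We recover $j''\lambda$ from its supremum as in Solovay [S74]. The destruction uses a variant of the forcing to add a nonreflecting stationary set, as employed by Apter and Shelah [AS97]. Coding by killing stationary sets appears in [FM09], and coding through canonical functions in [AF09]. Building a master condition gradually is due to Magidor [M79]. For standard facts on Easton iterations and lifting, see [C10].

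Let us begin with some preparation in $V$. A *stage* is an uncountable regular cardinal. Fix a Laver function $\ell:\kappa\to V_\kappa$ [L78]. Thus, for every set $y$ and all large enough $\chi$, some $\chi$-supercompactness embedding $j$ has $j(\ell)(\kappa)=y$. For each stage $\lambda$ fix an enumeration $\tau^\lambda=\langle\tau_\beta:\beta<\lambda^+\rangle$ of $H(\lambda^+)$, subject to two requirements:

- $\tau^\kappa_0=\ell$.
- Suppose that $\lambda<\kappa$, that $\iota$ is the largest inaccessible $\le\lambda$, and that $\ell(\iota)$ is a pair $(t,r)$ where $t(\lambda)$ is such an enumeration. Then $\tau^\lambda=t(\lambda)$.

Our forcing $\mathbb P$ is the Easton support iteration which first adds a Cohen real and then forces with a poset $\mathbb S_\lambda$ at each stage $\lambda$. We write $\mathbb P_\lambda$ for the part before stage $\lambda$ and $\mathbb P_{\lambda+1}$ for the part including it, and similarly for a generic $G$. Since $\mathbb S_\lambda$ will be a subset of $H(\lambda^+)$, we may assume that $\mathbb P_\lambda\in H(\lambda^+)$ and $\mathbb P_{\lambda+1}\subseteq H(\lambda^+)$. Objects attached to a stage carry it as a superscript when necessary.

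Fix a stage $\lambda$. Taking always the first candidate in $\tau^\lambda$, choose a partition $\langle T_u:u\in H(\lambda)\rangle$ of $\lambda\cap\operatorname{cof}(\omega)$ into stationary sets, and surjections $e_\eta:\lambda\to\eta$ for $0<\eta<\lambda^+$. Put $e_0=\emptyset$. For $\alpha<\lambda$ of uncountable cofinality, let
$$X_\alpha=\{u: T_u\cap\alpha\text{ is stationary in }\alpha\},\qquad x_\alpha=X_\alpha\cap\lambda .$$
Call $\alpha$ *faithful* if $\operatorname{cf}(\alpha)^+<\lambda$, the set $x_\alpha$ is a cofinal subset of $\alpha$, and $X_\alpha$ is an elementary submodel of $H(\lambda)$ with transitive collapse $H(\operatorname{cf}\alpha)$. These notions are always computed in $V$.

For faithful $\alpha$ and $\beta<\lambda^+$, define the following sets, taking Skolem hulls in $\mathcal H=(H(\lambda^+),\in,\tau^\lambda)$:
$$\begin{aligned}
W_0(\alpha)&=\operatorname{Hull}\big(\operatorname{cf}(\alpha)^+\cup\{\alpha,\mathbb P_\lambda\}\big),\\
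W_{\beta+1}(\alpha)&=\operatorname{Hull}\big(W_\beta(\alpha)\cup\{W_\beta(\alpha),\tau_\beta\}\big),\\
W_\beta(\alpha)&=\textstyle\bigcup\{W_\zeta(\alpha):\zeta\in e_\beta''x_\alpha\}\quad\text{for limit }\beta .
\end{aligned}$$
Each has size $\operatorname{cf}(\alpha)^+$. Let $g_\beta(\alpha)=\sup\big(W_\beta(\alpha)\cap\operatorname{cf}(\alpha)^{++}\big)$.

An elementary embedding $j:V\to M$, not necessarily definable in $V$, is *$\lambda$-faithful* if $(\lambda^+)^M=\lambda^+$ and $\sigma=\sup j''\lambda$ is in $M$ a faithful ordinal of stage $j(\lambda)$, with $X_\sigma=j''H(\lambda)$. Every $\lambda$-supercompactness embedding is $\lambda$-faithful, by Solovay's argument. Indeed, $j''T_u$ is stationary in $\sigma$ for every $u$. Conversely, a piece of $j(\vec T)$ which is stationary in $\sigma$ meets the $\omega$-club $j''\lambda$, and so has its index in the range of $j$.

For a $\lambda$-faithful $j$, put
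$$W_\beta=j(\alpha\mapsto W_\beta(\alpha))(\sigma),\qquad \xi_\beta=j(g_\beta)(\sigma).$$
Since $j(e_\beta)''x_\sigma=j''\beta$, the $W_\beta$ form a continuous $\in$-chain of elementary submodels of $j(\mathcal H)$, each of size $\lambda^+$ in $M$. We have $\lambda^+\cup\{\sigma,j(\mathbb P_\lambda),j''H(\lambda)\}\subseteq W_0$ and $j(\tau_\beta)\in W_{\beta+1}$. The ordinals $\xi_\beta=W_\beta\cap(\lambda^{++})^M$ form a continuous, strictly increasing sequence.

Now work in $V[G_\lambda]$ to define $\mathbb S_\lambda$. Code elements of $H(\lambda^+)$ by subsets of $\lambda$ in the usual way, letting $\emptyset$ and all non-codes code $\emptyset$. A *list* is a sequence $l$ of elements of $H(\lambda^+)$ of length less than $\lambda^+$. By recursion on its length we define a poset $Q(l)\in H(\lambda^+)$, and we write $Q_\eta$ for $Q(l\restriction\eta)$. Along with it we define a continuous increasing function $h$. Let $h(0)=0$, and let $h(\eta+1)$ be least above $h(\eta)$ such that the pair $(l\restriction(\eta+1),Q_{\eta+1})$ has a $\mathbb P_\lambda$-name $\tau_\beta$ with $\beta<h(\eta+1)$.

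Suppose that $\eta\in\operatorname{dom}l$ and that $K_\eta\subseteq Q_\eta$ is generic. In $V[G_\lambda][K_\eta]$ we define three subsets $Z_\eta$, $Y_\eta$ and $E_\eta$ of $\lambda$. The first is the set named by the list:
$$Z_\eta=\{\beta<\lambda:(\beta,q)\in l(\eta)\text{ for some }q\in K_\eta\}.$$

For the second, let $\alpha$ be faithful, and put $\bar\lambda=\operatorname{cf}\alpha$ and $y=e_\eta''x_\alpha$. Write $\pi_x$ for the transitive collapse of a set $x$ of ordinals. We say that $\alpha$ *passes test $\eta$* if

- $Z^{\bar\lambda}_{\operatorname{otp}y}=\pi_{x_\alpha}''(Z_\eta\cap x_\alpha)$, and
- if $\eta$ is a limit ordinal, then $Z^{\bar\lambda^+}_{g_{h(\eta)}(\alpha)}$ codes $\pi_y''\{\zeta\in y:\alpha\in Z_\zeta\}$.

The sets with superscripts come from earlier stages. Let $Y_\eta$ be the set of faithful ordinals which fail test $\eta$.

The meaning of the test appears when a $\lambda$-faithful $j$ has been lifted to $V[G_\lambda][K_\eta]$. Marking the objects of the target model with a star, we see that $\sigma\notin j(Y_\eta)$ holds exactly when
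$$Z^{*\lambda}_\eta=Z_\eta\quad\text{and, for limit }\eta,\quad Z^{*\lambda^+}_{\xi_{h(\eta)}}\text{ codes }\{\zeta<\eta:\sigma\in j(Z_\zeta)\}.\tag{$*$}$$

The third set $E_\eta$ is empty unless $\lambda=\nu^+$ for a stage $\nu$. In that case we call $\lambda$ a *coding stage*, and we first define $a_\eta\in H(\lambda)$.

- If $\operatorname{cf}\eta\ne\lambda$, then $a_\eta$ is the set coded by $Z_\eta$ when this set is in $H(\lambda)$, and is $0$ otherwise.
- If $\operatorname{cf}\eta=\lambda$, then $a_\eta=1$ when $a\restriction\eta$ spells some set, and $a_\eta=0$ otherwise.

Here $a\restriction\eta$ *spells* $u\subseteq\lambda$ if, for a continuous increasing sequence $\langle\zeta_\gamma:\gamma<\lambda\rangle$ cofinal in $\eta$, we have $a_{\zeta_\gamma}=u\cap\gamma$ for all but nonstationarily many $\gamma$ of cofinality $\omega$. Any two such sequences agree on a club, so the choice of sequence is irrelevant and $u$ is unique. Now put
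$$E(\eta,z)=\{\gamma<\lambda:\operatorname{cf}\gamma=\nu\text{ and }Z^\nu_\gamma\text{ codes }(\operatorname{otp}(e_\eta''\gamma),z)\},\qquad E_\eta=E(\eta,a_\eta).$$
Modulo the nonstationary ideal, $E(\eta,z)$ does not depend on the choice of $e_\eta$.

A condition in $Q(l)$ is a function $q$ whose domain is a subset of $\operatorname{dom}l$ of size less than $\lambda$. Each $q(\eta)$ is a pair $(s,c)$ of sequences of successor length below $\lambda$, where $s$ has values in $H(\lambda)^V$ and $c$ has values in $2$. We require that $q\restriction\eta$ is in $Q_\eta$ and forces:

(i) for each $\alpha\in Y_\eta\cap\operatorname{dom}s$, either $s''x_\alpha\not\subseteq X_\alpha$ or $s$ vanishes on a club in $\alpha$;

(ii) $c^{-1}\{0\}$ is closed and disjoint from $E_\eta$.

The order is coordinatewise end extension. The *height* of $q$ is the supremum of the lengths of its sequences. Restriction shows that $Q_\eta$ is a complete subposet of $Q(l)$. Any $s$ can be lengthened by zeros followed by an arbitrary last value, and any $c$ by ones followed by a zero at a successor position.

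Finally, $\mathbb S_\lambda$ consists of the pairs $(l,q)$ with $q\in Q(l)$, ordered by extension in both components. It adds a generic list $L$ of length $\lambda^+$, and then a generic $K\subseteq Q(L)=\bigcup_\eta Q_\eta$. Let $F_\eta:\lambda\to H(\lambda)^V$ be the union of the sequences $s$ occurring in $K$ at coordinate $\eta$.

The *limit* of a directed set of fewer than $\lambda$ conditions is formed by taking the union of the lists, taking the unions of the sequences at each coordinate, and appending $0$ to each of these sequences that has limit length. Call the positions of these zeros the *new points*. By induction on coordinates, the limit is a condition provided that (i) and (ii) are forced at the new points. A descending sequence is *tidy* if each term with a limit index extends the limit of the earlier terms.

**Limit Lemma.** *The limit of a tidy sequence of length less than $\lambda$ satisfies (i) at its new points. It also satisfies (ii), except possibly when $\lambda=\nu^+$ is a coding stage and the length has cofinality $\nu$.*

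**Proof:** A new point $\alpha$ has the same cofinality as the length of the sequence, which gives the statement about (ii). If this cofinality is uncountable, then the new points of the earlier limits contain a club in $\alpha$, and the value there is $0$. ∎

In the iteration we take limits stage by stage, using names. Taking limits is thus a winning strategy for the closure game in the indicated lengths. In particular, everything after the Cohen real is countably closed.

**Structure Lemma.** *The forcing $\mathbb P$ preserves ZFC, cofinalities and GCH, and its part after stage $\lambda$ adds no $\lambda$-sequences. In $V[G]$ the following hold at every stage $\lambda$.*

1. *Every subset of $\lambda$ is $Z_\eta$ for some $\eta<\lambda^+$.*
2. *Each $F_\eta$ is nonzero on a stationary subset of $\lambda\cap\operatorname{cof}(\omega)$.*
3. *At a coding stage, for $z\in H(\lambda)$, we have $a_\eta=z$ if and only if $E(\eta,z)$ is nonstationary.*
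4. *At a coding stage, for $\operatorname{cf}\eta=\lambda$, we have $a_\eta=1$ if and only if $a\restriction\eta$ spells a set.*

**Proof:** Assume inductively that $\mathbb P_\lambda$ preserves cofinalities and GCH. We first verify 1–4 in $V[G_{\lambda+1}]$, and show that $\mathbb S_\lambda$ adds no sequences of length less than $\lambda$.

The list forcing is ${<}\lambda^+$-closed and has size $\lambda^+$. Two conditions of $Q(L)$ which agree on their common domain are compatible, so $Q(L)$ is $\lambda^+$-c.c. by the $\Delta$-system lemma. Every subset of $\lambda$ therefore has a name in $V[G_\lambda]$ contained in some $\lambda\times Q_\eta$. The generic list repeats this name cofinally often, which gives 1.

For 2, take a name for a club. Build a descending $\omega$-sequence in which the lengths of $s$ at coordinate $\eta$ interleave with decided points of the club. Take its limit, but give $s$ the value $1$ at its new point. This is a condition, since the new points have cofinality $\omega$.

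At a noncoding stage, distributivity follows from the Limit Lemma. So suppose that $\lambda=\nu^+$ is a coding stage. By genericity, $L^\nu$ agrees with any function $\nu^+\to H(\nu^+)$ of $V[G_\nu]$ on a stationary subset of $\nu^+\cap\operatorname{cof}(\nu)$. Apply this to a function sending $\gamma$ to a name for a code of $(\operatorname{otp}(e_\eta''\gamma),z)$. Since $Q(L^\nu)$ is $\nu^+$-c.c., it follows that every $E(\eta,z)$ is stationary in $V[G_\lambda]$, and hence in $V[G_\lambda][L]$.

Work in the latter model, and suppose that $q$ forces $a_\eta\neq z$. Then $q\restriction\eta$ already forces this. Choose an elementary submodel $N$ of a large $H(\chi)$, containing the relevant objects, such that
$$|N|=\nu,\qquad N^{<\nu}\subseteq N,\qquad \gamma=N\cap\lambda\in E(\eta,z).$$
Below $q$, build a tidy $\nu$-sequence of conditions in $N$ meeting every dense open set in $N$. Its limit has domain $N\cap\lambda^+$, and all its new points equal $\gamma$. For $\zeta\in N\cap\lambda^+$ we have $\operatorname{otp}(e_\zeta''\gamma)=\operatorname{otp}(N\cap\zeta)$. So $\gamma\in E_\zeta$ would imply $\zeta=\eta$ and $a_\eta=z$. The limit is therefore a condition.

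Taking $\eta=0$ and $z\ne a_0$ proves distributivity. In general, the argument shows that $q$ forces $E(\eta,z)$ to remain stationary. Since coordinate $\eta$ adds a club disjoint from $E(\eta,a_\eta)$, we have 3.

For 4, note that the quotient $Q(L)/K_\eta$ is countably closed. Given a descending $\omega$-sequence in it, take a member of $K_\eta$ below all the restrictions to $\eta$, and use the limit on the remaining coordinates. So the quotient preserves stationary subsets of $\lambda\cap\operatorname{cof}(\omega)$. Suppose that $a\restriction\eta$ spells $u$ in $V[G_{\lambda+1}]$, and take $\langle\zeta_\gamma\rangle$ from $V$. Then $\beta\in u$ exactly when $\{\gamma\in\operatorname{cof}(\omega):\beta\in a_{\zeta_\gamma}\}$ is stationary. Hence $u\in V[G_\lambda][K_\eta]$, and $a\restriction\eta$ spells it there, so $a_\eta=1$. The converse holds because spelling is upward absolute.

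The forcing after stage $\lambda$ consists of $\mathbb S_{\lambda^+}$, which adds no $\lambda$-sequences, followed by a $(\lambda+1)$-strategically closed iteration. So 1–4 persist, and ZFC is preserved. The poset $\mathbb P_{\lambda+1}$ preserves cofinalities above $\lambda$ and forces $2^\lambda=\lambda^+$. Factoring at each regular $\lambda$ now shows that cofinalities are preserved and that GCH holds at regular cardinals. For singular $\nu$, factoring at $\operatorname{cf}\nu$ gives $2^\nu=\nu^{\operatorname{cf}\nu}=\nu^+$. The same argument for initial segments of $\mathbb P$ carries the induction. ∎

We can now prove the first half of the Main Theorem.

**Theorem.** *In $V[G]$, the Mitchell order wellorders the $\lambda$-measures for every regular $\lambda$.*

**Proof:** Let $\mu$ be a $\lambda$-measure, with ultrapower $j:V[G]\to N_\mu$. Let $M=\bigcup_\alpha j(V_\alpha^V)$ and $\sigma=\sup j''\lambda$.

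**Lemma.** *The embedding $j\restriction V:V\to M$ is $\lambda$-faithful.*

**Proof:** The forcing is proper and preserves cofinalities, so it preserves stationary sets of ordinals of cofinality $\omega$. Thus the $T_u$ remain stationary and, by elementarity, $M$ and $N_\mu$ compute $X_\sigma$ in the same way. Solovay's argument in $V[G]$ now gives $X_\sigma=j''H(\lambda)^V$. In particular $j''\lambda\in M$, and so $P(\lambda)^V\subseteq M$.

It remains to see that $H(\lambda)^M=H(\lambda)^V$. We show that $P(\lambda)^M\subseteq V$ by the argument of [HS98]. Otherwise, let $\delta\le\lambda$ be least such that some $B\subseteq\delta$ lies in $M\setminus V$. Then $B$ is fresh over $V$, so $\operatorname{cf}\delta=\omega$ by the Key Lemma. By countable closure, $B$ has a Cohen name $\dot B\in V$. This name is coded by a subset of $\lambda$, so it is in $M$. The Cohen real is $M$-generic, so one of its conditions forces $\dot B=\check B$ over $M$. That condition computes $B$ from $\dot B$ in $V$, a contradiction. ∎

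**Lemma.** *For every $\eta<\lambda^+$, we have $\sigma\notin j(Y_\eta)$.*

**Proof:** The function $j(F_\eta)$ maps $x_\sigma=j''\lambda$ into $X_\sigma$. If $\sigma\in j(Y_\eta)$, then by (i) it vanishes on a club $C\subseteq\sigma$. Then $F_\eta$ vanishes on the $\omega$-club $j^{-1}[C]$, contrary to part 2 of the Structure Lemma. ∎

So $(*)$ holds for every $\eta$. Its first clause says that $N_\mu$ has the true sequence $\langle Z_\eta^\lambda:\eta<\lambda^+\rangle$ at stage $\lambda$. Let $a$ be the sequence defined at the coding stage $\lambda^+$, and let $a^*$ be its counterpart in $N_\mu$. For $\xi<(\lambda^{++})^{N_\mu}$, the model $N_\mu$ computes $E(\xi,a^*_\xi)$ correctly modulo a nonstationary set, and contains a club avoiding it. Part 3 of the Structure Lemma gives
$$a^*=a\restriction(\lambda^{++})^{N_\mu}.$$

Now put
$$u_\mu=\{\eta<\lambda^+:\sigma\in j(Z_\eta)\},\qquad \delta_\mu=\sup_{\beta<\lambda^+}\xi_\beta\le(\lambda^{++})^{N_\mu}.$$
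For limit $\eta$, the ordinal $\xi_{h(\eta)}$ has cofinality at most $\lambda$, so the second clause of $(*)$ gives $a_{\xi_{h(\eta)}}=u_\mu\cap\eta$. Thus $\delta_\mu$ has cofinality $\lambda^+$ and $a\restriction\delta_\mu$ spells $u_\mu$. In particular, $a_{\delta_\mu}=1$.

The set $u_\mu$ determines $\mu$. Indeed, since $x_\sigma=j''\lambda$, the embedding $j$ is the ultrapower by $\{Z_\eta:\eta\in u_\mu\}$, and $\mu$ is the image of that ultrafilter under $\alpha\mapsto x_\alpha$.

Let $\mu'$ be another $\lambda$-measure. If $\delta_\mu=\delta_{\mu'}$, then $u_\mu=u_{\mu'}$ and so $\mu=\mu'$. Suppose that $\delta_\mu<\delta_{\mu'}$. Then $N_{\mu'}$ has the true $a\restriction(\delta_\mu+1)$, and sees that $\delta_\mu$ has cofinality $\lambda^+$. By part 4 of the Structure Lemma, applied in $N_{\mu'}$, the sequence $a\restriction\delta_\mu$ spells a set there. This set can only be $u_\mu$. Since $N_{\mu'}$ also contains the sequences $\langle Z_\eta\rangle$ and $\langle x_\alpha\rangle$, it contains $\mu$.

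So any two distinct $\lambda$-measures are comparable. Finally, if $\mu\lhd\mu'$, then $N_{\mu'}$ computes $(\lambda^{++})^{N_\mu}$ from $\lambda^+$ many functions, and therefore $(\lambda^{++})^{N_\mu}<(\lambda^{++})^{N_{\mu'}}$. Hence $\lhd$ is a wellorder. ∎

We turn to the second half. A $\theta$-measure projects to a $\lambda$-measure for each stage $\lambda$ between $\kappa$ and $\theta$, and every projection has to pass its tests. We will therefore build the projections in increasing order, writing the record of each one into the list at the next stage.

**Theorem.** *The cardinal $\kappa$ is supercompact in $V[G]$.*

**Proof:** Fix $r\in\mathbb P$ and a regular $\theta\ge\kappa$ so large that $r\in\mathbb P_\theta$. It suffices to find an extension of $r$ forcing that $\kappa$ is $\theta$-supercompact. Choose a sufficiently closed supercompactness embedding $j:V\to M$, at least $\theta^{++}$-closed, with
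$$j(\ell)(\kappa)=\big(\langle\tau^\lambda:\kappa\le\lambda\le\theta^+\rangle,\ r\big).$$
By the choice of the enumerations, $j(\mathbb P)$ agrees with $\mathbb P$ through stage $\theta^+$. The embedding is $\lambda$-faithful for every stage $\lambda\in[\kappa,\theta]$.

By recursion on $\rho\le\theta^+$, we will prescribe in $V[G_\rho]$ a condition below $r(\rho)$ that the stage $\rho$ generic must contain, assuming that the earlier prescriptions have been met. Through stage $\kappa$ we simply prescribe $r$. There are no inaccessibles above $\kappa$, so names for the prescriptions will form a condition below $r$. This will be the desired extension.

For each stage $\lambda\in[\kappa,\theta]$, we will also build in $V[G_{\lambda+1}]$ a sequence $\langle m_\eta:\eta<\lambda^+\rangle$ in $j(\mathbb P_{\lambda+1})/G_{\lambda+1}$, called *block $\lambda$*. We maintain that the blocks, placed one after another, form a tidy sequence below $r$ on the stages not yet reached. At each stage already reached, the generic will contain the components of all their terms.

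In discussing block $\lambda$, the symbols $\sigma,W_\beta,\xi_\beta,L,K,Q_\eta,Z_\eta,h$ refer to stage $\lambda$. Put $W'_\beta=W_\beta[G_{\lambda+1}]$. Since $\mathbb P_{\lambda+1}$ is both an element and a subset of $W_\beta$, we have
$$W'_\beta\prec H(j(\lambda)^+)^{M[G_{\lambda+1}]},\qquad W'_\beta\cap\lambda^{++}=\xi_\beta,\qquad H(\lambda^+)^{V[G_{\lambda+1}]}\subseteq W'_\beta .$$
The last inclusion yields a closure property:

$(\dagger)$ If $A\in W'_\beta$ has size at most $\lambda^+$, then every sequence in $V[G_{\lambda+1}]$ of elements of $A$, of length less than $\lambda^+$, belongs to $W'_\beta$.

The conditions $m_\eta$ will have the following properties.

(A) $m_\eta\in W'_{h(\eta+1)}$.

(B) The stage $\lambda^+$ component of $m_\eta$ is $(l_\eta,q^*)$, where $q^*$ does not depend on $\eta$.

(C) $m_\eta$ lies below $j(p)$ for every $p\in G_\lambda$, and so forces that $j$ lifts to $V[G_\lambda]$. Its stage $j(\lambda)$ component has the list $j(L\restriction(\eta+1))$, and extends $j(q)$ for every $q\in K_{\eta+1}$.

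(D) There is a $Q(l_\eta)$-name $\varepsilon_\eta$ such that $m_\eta$ forces $\sigma\in j(Z_\eta)\leftrightarrow\varepsilon_\eta=1$.

(E) The condition $(l_\eta,q^*)$ forces that all the sequences $s$ and $c$ in the stage $\lambda^{++}$ component of $m_\eta$ have length between $\xi_{h(\eta)}$ and $\xi_{h(\eta+1)}$.

When block $\lambda$ is complete, let $\delta_\lambda=\sup_\beta\xi_\beta<\lambda^{++}$. By (A), the list $\bigcup_\eta l_\eta$ has length at most $\delta_\lambda$. Pad it with empty entries to a list $l$ of length $\delta_\lambda+1$, and prescribe $(l,q^*)$ at stage $\lambda^+$. This ensures that $Z^{\lambda^+}_{\delta_\lambda}=\emptyset$. At a stage $\nu^+$ with $\nu$ singular, prescribe the limit of the components of all the earlier terms, which exists by the Limit Lemma.

It remains to build the blocks. The first lemma starts a block, and the second completes it.

**Lemma.** *Suppose that the earlier blocks have been built and $G_{\lambda+1}$ meets the prescriptions. Then some $n\in W'_0$ is a condition of $j(\mathbb P_\lambda)/G_{\lambda+1}$ lying below $r$, below the limit of the earlier blocks, and below $j(p)$ for every $p\in G_\lambda$.*

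**Proof:** If $\lambda=\kappa$, use $r$. It is in $W_0$ because $j(\ell)$ and $\sigma=\kappa$ are, and $j$ fixes $G_\kappa$ pointwise.

Suppose that $\lambda>\kappa$. Let $A$ be the union of all sets of size at most $\lambda$ of the form $f(\alpha)$, where $f\in j''H(\lambda)$ and $\alpha$ is in the closure of $j''\lambda$. Then $A\in W_0$ has size $\lambda$, and it includes $W^\nu_\beta$ for all stages $\nu\in[\kappa,\lambda)$ and all $\beta<\nu^+$. So every earlier term has a name in $A$, and by $(\dagger)$ the whole sequence of earlier terms is in $W'_0$.

This sequence is tidy and has length at most $\lambda$. By the Limit Lemma, its limit can fail to be a condition only at stage $\lambda^+$, and only when $\lambda=\nu^+$ with $\nu$ regular. In that case, by (E) for block $\nu$, every new point at stage $\lambda^+$ is $\delta_\nu$. Since $Z^\lambda_{\delta_\nu}=\emptyset$ codes no pair, $\delta_\nu$ lies in none of the sets $E_\eta$ of that stage. So the limit $n$ is a condition.

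If $\lambda=\nu^+$ with $\nu$ regular, then (C) for block $\nu$ finishes the proof. Suppose instead that $\lambda=\nu^+$ with $\nu$ singular. By (C), $n$ extends each $j(p)$ on the stages below $\sup j''\nu$, and it is trivial from there on. We must still define it on $[\sup j''\nu,j(\nu))$. Say that $p$ is *bounded at $\rho$* if $p\restriction\rho$ forces the height of $p(\rho)$ to be less than some fixed ordinal below $\rho$.

**Claim.** *The conditions bounded at every stage in $(\kappa^+,\nu)$ are dense in $\mathbb P_\nu$.*

**Proof:** We show by induction on cardinals $\chi$ that, for each stage $\iota\in[\kappa,\chi)$, any $p\in\mathbb P_\chi$ has an extension which agrees with it through stage $\iota$ and is bounded throughout $(\iota^+,\chi)$.

Suppose that there is a last stage $\rho$ in this interval. By mixing, extend $p$ on $(\iota,\rho)$ so that the height of $p(\rho)$ is determined by $G_{\iota+1}$. There are at most $\iota^+$ possible values, so the result is bounded at $\rho$. Then apply the induction hypothesis below $\rho$.

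The only other nontrivial case is that of a limit cardinal $\chi$, which must be singular. Choose a stage $\iota'<\chi$ above both $\iota$ and $\operatorname{cf}\chi$. Leaving $p$ fixed through $\iota'$, build a tidy sequence of length $\operatorname{cf}\chi$ whose successor terms are bounded on longer and longer initial parts of $(\iota'^+,\chi)$. Its limit is bounded on the whole of that interval. One more use of the induction hypothesis handles $(\iota^+,\iota'^+]$. ∎

Let $\rho\in[\sup j''\nu,j(\nu))$ be a stage of $M$, and suppose that $n\restriction\rho$ lies below $j(p)\restriction\rho$ for all $p\in G_\nu$. Let $n(\rho)$ name the limit of the directed set $\{j(p)(\rho):p\in G_\nu\}$, which has size at most $\nu^+$.

**Claim.** *This limit is forced to be a condition.*

**Proof:** Its new points have cofinality at most $\nu^+<j(\kappa)$, so (ii) holds. For (i), let
$$B=\{j(f)(\rho):f\in V\}\prec M,\qquad \alpha=\sup(B\cap\rho).$$
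We have $|B\cap\rho|\le\nu^+$, so $\alpha<\rho$. Bounded conditions are dense, and sequences can be lengthened past any given bounds. Hence the new point of every $s$ in the limit is exactly $\alpha$. We may assume that $\alpha$ is faithful for stage $\rho$ in $M$, since otherwise (i) asks for nothing.

The hull $B$ collapses to the ultrapower of $V$ by the $\kappa$-complete ultrafilter $D$ on $\nu$ derived from $\rho$. So $B$ is closed under countable sequences, and $B\cap\alpha$ is an $\omega$-club in $\alpha$. Every piece of the stage $\rho$ partition which is stationary in $\alpha$ therefore meets $B$, and so has its index in $B$. That is,
$$X_\alpha\subseteq B\cap H(\rho)^M .$$

This inclusion is proper. Indeed, $D$ is nonprincipal and there are no measurables above $\kappa$, so $j_D(\kappa)>\kappa$. If equality held, then $B\cap H(\rho)^M$ would collapse to the true $H(\operatorname{cf}\alpha)$. The image $j_D(\kappa)$ of $j(\kappa)$ would then be an inaccessible above $\kappa$.

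So fix $j(f)(\rho)\in H(\rho)^M\setminus X_\alpha$, where $f(\rho')\in H(\rho')$ for each stage $\rho'<\nu$. Let $p$ be a bounded condition, with bounds given by a function $b$. Since $x_\alpha\subseteq B$ is cofinal in $\alpha$, there is a function $g$ with $b(\rho')<g(\rho')<\rho'$ for all $\rho'$ and with $j(g)(\rho)\in x_\alpha$. At each stage $\rho'\in(\kappa^+,\nu)$, lengthen every $s$ in $p(\rho')$ by zeros, and give it the value $f(\rho')$ at position $g(\rho')$.

By density, every member of $G_\nu$ has an extension of this form in $G_\nu$. Thus every $s$ in our limit sends some point of $x_\alpha$ outside $X_\alpha$, and (i) holds. ∎

There are no inaccessibles of $M$ in this interval, so the resulting $n$ has legitimate support. Its new part is definable from $j(\mathbb P_\lambda)$, $j''H(\lambda)$ and $G_\nu$. Hence $n\in W'_0$. ∎

**Lemma.** *There is a tidy block $\lambda$ below $n$ satisfying (A)–(E).*

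**Proof:** Let $q^*$ be the second component of $n(\lambda^+)$. Given the terms before $\eta$, we construct $m_\eta$ in three moves.

*First*, we find a condition $m$ below the earlier terms which satisfies (C) with $\eta$ in place of $\eta+1$. For $\eta=0$ use $n$, and at a successor use the preceding term.

For limit $\eta$, begin with the limit of the earlier terms. It exists at stage $\lambda^+$ because $q^*$ is constant, and at the later stages by the Limit Lemma. At stage $j(\lambda)$ it uses only coordinates below $\sup j''\eta$, and there it already extends every $j(q)$ with $q\in K_\eta$. Extend its list to $j(L\restriction\eta)$, and on the coordinates in $[\sup j''\eta,j(\eta))$ use the limit of $j''K_\eta$.

All new points on these coordinates equal $\sigma$. This ordinal has cofinality $\lambda<j(\kappa)$, so (ii) holds. For (i), consider such a coordinate $\zeta\in j(\operatorname{dom}q)$, where $q\in K_\eta$. By density there are $q'\le q$ in $K_\eta$ and $\beta<\lambda$ such that the sequences $s$ of $q'$ at the coordinates in $\operatorname{dom}q$ have pairwise distinct values at $\beta$. If the sequence $s$ of $j(q')$ at $\zeta$ had its value at $j(\beta)$ in the range of $j$, then $\zeta$ would also be in that range, which it is not. So this sequence maps a point of $x_\sigma$ outside $X_\sigma$, and (i) holds.

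*Second*, we make $\sigma$ pass the test. Suppose that $\eta$ is a limit. By (A), the stage $\lambda^+$ list of $m$ has length at most $\xi_{h(\eta)}$. Pad it to that length, and append a name for a code of $\{\zeta<\eta:\varepsilon_\zeta=1\}$. This is possible because each $\varepsilon_\zeta$ is a $Q(l_\zeta)$-name. By (D), the resulting condition forces the second clause of $(*)$.

For every $\eta$, the first clause of $(*)$ is automatic, since the two sides share the same stage $\lambda$ generic. Our condition forces that $j$ lifts to $V[G_\lambda][K_\eta]$, so it forces $\sigma\notin j(Y_\eta)$. We may therefore extend the stage $j(\lambda)$ list to $j(L\restriction(\eta+1))$, and put the limit of $j''K_{\eta+1}$ on the single new coordinate $j(\eta)$. Its new points equal $\sigma$, where both (i) and (ii) now hold. This gives (C).

*Third*, we decide whether $\sigma\in j(Z_\eta)$. By mixing, extend the condition above stage $\lambda^+$ so that the answer depends only on the stage $\lambda^+$ generic. We do this without changing the list at stage $j(\lambda)$, which is possible because $j(Z_\eta)$ has a $j(Q_\eta)$-name. Also lengthen all the sequences $s$ and $c$ at stage $\lambda^{++}$ past $\xi_{h(\eta)}$.

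The answer and the height of the stage $\lambda^{++}$ component are now given by $\mathbb S_{\lambda^+}$-names. This poset is a ${<}\lambda^{++}$-closed list forcing followed by a $\lambda^{++}$-c.c. forcing. So, by extending only the list, say to $l_\eta$, we can make the answer equal to a $Q(l_\eta)$-name $\varepsilon_\eta$ and force a bound below $\lambda^{++}$ on the height. This defines $m_\eta$ and gives (D).

Finally, all parameters of this construction belong to $W'_{h(\eta+1)}$. For the preceding term this is (A). At a limit $\eta$, the sequences of earlier terms and of the names $\varepsilon_\zeta$ belong there by $(\dagger)$, applied to $W'_{h(\eta)}$. By the definition of $h$, the model contains $j(\tau)$ for a name $\tau$ of $(L\restriction(\eta+1),Q_{\eta+1})$. It also contains $j\restriction\operatorname{trcl}\{\tau\}$, which is computed from $j''\lambda$ and the image of the first surjection of $\lambda$ onto $\operatorname{trcl}\{\tau\}$. From these objects and $G_{\lambda+1}$ it computes names for $j''K_\eta$ and $j''K_{\eta+1}$.

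By elementarity, we may choose $m_\eta$, $\varepsilon_\eta$ and the bound on the height inside $W'_{h(\eta+1)}$. This gives (A) and (E). ∎

Now suppose that $G$ meets all the prescriptions. Evaluate the names $\varepsilon_\eta$ of block $\theta$ by the stage $\theta^+$ generic. For $Y\subseteq P_\kappa\theta$, put $Y\in\mu$ when
$$\{\alpha<\theta:\alpha\text{ is faithful and }x_\alpha\in Y\}=Z_\eta\quad\text{for some $\eta$ with }\varepsilon_\eta=1 .$$

Consider any $\theta$-sequence of subsets of $P_\kappa\theta$ in $V[G]$. For some $\eta<\theta^+$, it lies in $V[G_\theta][K_\eta]$ and all the corresponding subsets of $\theta$ are listed before $\eta$. Force over $V[G_{\theta^++1}]$ below the remainder of $m_\eta$. By (C), the embedding $j$ lifts to $V[G_\theta][K_\eta]$. By (D), and since $x_\sigma=j''\theta$, each member $Y$ of the sequence satisfies
$$Y\in\mu\iff j''\theta\in j(Y).$$
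The same observation shows that the answer does not depend on the index at which a set is listed.

Each instance of being a $\kappa$-complete normal fine ultrafilter involves at most $\theta$ sets. So $\mu$ is a normal fine measure on $P_\kappa\theta$ in $V[G]$. ∎

This completes the proof of the Main Theorem. Counting measures is now easy.

**Corollary.** *If a supercompact cardinal is consistent, then so is GCH together with a cardinal $\gamma$ such that $P_\gamma\gamma^+$ carries exactly one normal fine measure.*

**Proof:** In $V[G]$, let $\gamma$ be the least cardinal which is $\gamma^+$-supercompact. If there were two such measures, one would lie in the ultrapower by the other. There $\gamma$ would be $\gamma^+$-supercompact, and reflection would give a smaller example. ∎

In fact, every smaller value left open by [ACH07] occurs.

**Corollary.** *In $V[G]$, let $\lambda\ge\kappa$ be regular, and let $\chi$ be a finite or infinite cardinal with $1\le\chi\le\lambda^+$. Then there is an inner model of ZFC and GCH, closed under $\lambda$-sequences, in which $P_\kappa\lambda$ carries exactly $\chi$ normal fine measures.*

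**Proof:** Since $\kappa$ is supercompact, $P_\kappa\lambda$ carries more than $2^\lambda$ normal fine measures [M71]. Take the ultrapower by the one with Mitchell rank $\chi$ among them. It includes $H(\lambda^+)$, so its normal fine measures on $P_\kappa\lambda$ are exactly the predecessors of that measure. ∎

**Remark.** Linearity on $P_\kappa\lambda$ also holds in $V[G]$ when $\operatorname{cf}\lambda<\kappa$. In that case the ultrapower by any normal fine measure on $P_\kappa\lambda$ is closed under $\lambda^+$-sequences, so the measure is the projection of a $\lambda^+$-measure with the same ultrapower. The proof does not treat singular $\lambda$ of cofinality at least $\kappa$, and it uses the absence of inaccessibles above $\kappa$. It also leaves open whether the full Ultrapower Axiom is consistent with a supercompact cardinal.

## Bibliography

[ACH07] A. W. Apter, J. Cummings and J. D. Hamkins, *Large cardinals with few measures*, Proc. Amer. Math. Soc. **135** (2007), 2291–2300.

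[AF09] D. Asperó and S.-D. Friedman, *Large cardinals and locally defined well-orders of the universe*, Ann. Pure Appl. Logic **157** (2009), 1–15.

[AKP26] A. W. Apter, E. Kaplan and A. Poveda, *The number of measures on very large measurable cardinals*, arXiv:2603.11710.

[AS97] A. W. Apter and S. Shelah, *On the strong equality between supercompactness and strong compactness*, Trans. Amer. Math. Soc. **349** (1997), 103–128.

[C10] J. Cummings, *Iterated forcing and elementary embeddings*, in Handbook of Set Theory, Springer (2010), 775–883.

[FM09] S.-D. Friedman and M. Magidor, *The number of normal measures*, J. Symbolic Logic **74** (2009), 1069–1080.

[G18] G. Goldberg, *The linearity of the Mitchell order*, J. Math. Logic **18** (2018); arXiv:1706.07141.

[G20] G. Goldberg, *The Ultrapower Axiom*, dissertation, Harvard University; arXiv:2006.03293.

[H98] J. D. Hamkins, *Small forcing makes any cardinal superdestructible*, J. Symbolic Logic **63** (1998), 51–58.

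[HS98] J. D. Hamkins and S. Shelah, *Superdestructibility: a dual to Laver's indestructibility*, J. Symbolic Logic **63** (1998), 549–554.

[K25] E. Kaplan, *The number of normal measures, revisited*, arXiv:2507.20466.

[K70] K. Kunen, *Some applications of iterated ultrapowers in set theory*, Ann. Math. Logic **1** (1970), 179–227.

[L78] R. Laver, *Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing*, Israel J. Math. **29** (1978), 385–388.

[M71] M. Magidor, *There are many normal ultrafilters corresponding to a supercompact cardinal*, Israel J. Math. **9** (1971), 186–192.

[M79] M. Magidor, *On the existence of nonregular ultrafilters and the cardinality of ultrapowers*, Trans. Amer. Math. Soc. **249** (1979), 97–111.

[Mi74] W. J. Mitchell, *Sets constructible from sequences of ultrafilters*, J. Symbolic Logic **39** (1974), 57–66.

[S74] R. M. Solovay, *Strongly compact cardinals and the GCH*, in Proceedings of the Tarski Symposium, Amer. Math. Soc. (1974), 365–372.
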